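\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\WW}{\mathbf{W}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\fj}{\mathfrak{j}}
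\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dv}{div}

\title[Resolution of 1-foliations in large characteristic]{Resolution of 1-foliations of rank or corank one in every dimension and large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\textsc{Abstract.} We resolve the singularities of $1$-foliations of rank one or corank one on varieties of any dimension $d$, when the characteristic exceeds an explicit bound depending only on $d$. Such a foliation has multiplicative singularities on a regular projective modification, and becomes regular on a regular tame Deligne--Mumford stack. Under the same bound we solve Giraud's problem on the normal form of a function modulo $p$-th powers. These statements were previously known in dimension at most three.
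\end{quote}

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. By Jacobson's correspondence, $1$-foliations on normal $k$-varieties encode purely inseparable morphisms of height one. Those of rank one are the $p$-closed vector fields, and describe quotients of degree $p$. Those of corank one are the kernels of exact forms $du$, and describe the covers $z^p=u$. Their singularities were resolved on surfaces and threefolds by Posva \cite{Pos24}, who built on the normal form theorems of Giraud \cite{Gir83} and Cossart \cite{Cos87}. The case of surfaces in characteristic two is due to Hirokado \cite{Hir99}. To our knowledge no resolution theorem for $1$-foliations was available in dimension four or more.

In this article we remove the restriction on the dimension, provided that $p$ is larger than
\[
p_d=(2d+3)^{2d(d+2)}.
\]
This bound depends neither on the variety nor on the foliation.

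\begin{thmintro}[\S\ref{ss:rank1} and \S\ref{ss:corank1}]\label{thm:A}
Let $X$ be a normal variety of dimension $d\geq 2$ over $k$, and assume $p>p_d$. Let $\sF$ be a $1$-foliation of rank one or of corank one on $X$, and let $Z\subsetneq X$ be closed. Then there are a projective birational morphism $f\colon X'\to X$ with $X'$ regular and an snc divisor $E\supset f^{-1}(Z)$, outside of which $f$ is an open immersion, such that:
\begin{enumerate}
\item $f^*\sF\cap T_{X'}(-\log E)$ is a sub-bundle of $T_{X'}(-\log E)$;
\item at every closed point there are \'etale coordinates in which $E$ is a union of coordinate hyperplanes and $f^*\sF$ is generated, up to saturation, by derivations of the forms $\partial/\partial x_i$ and $\sum_i\lambda_ix_i\,\partial/\partial x_i$ with $\lambda_i\in\bF_p$.
\end{enumerate}
\end{thmintro}

The multiplicative singularities in (b) cannot be removed on regular schemes, even in dimension two. As in \cite{Pos24}, they disappear once tame stacks are allowed.

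\begin{thmintro}[\S\ref{ss:stack1} and \S\ref{ss:stack2}]\label{thm:B}
For $X$ and $\sF$ as in Theorem~\ref{thm:A}, there is a proper birational morphism $f\colon\sX'\to X$ from a regular tame Deligne--Mumford stack such that $f^*\sF$ is regular.
\end{thmintro}

In \cite{Pos24} the theorems of Giraud and Cossart are the input of the proof. Here their analogue in dimension $d$ is a consequence.

\begin{thmintro}[\S\ref{ss:corank1}]\label{thm:C}
Let $X$ be a variety of dimension $d\geq 2$ over $k$, and assume $p>p_d$. Let $u\in\Gamma(X,\sO_X)$ be a function that is not a $p$-th power in $k(X)$. Then there is a projective birational morphism $f\colon X'\to X$ with $X'$ regular such that, \'etale-locally at every closed point,
\[
f^*u=h^p+x_1^{a_1}\cdots x_d^{a_d},
\]
where $h$ is regular, $x_1,\dots,x_d$ are local parameters, and some $a_i$ is prime to $p$.
\end{thmintro}

The proofs use no local resolution invariant. The main step is Theorem~\ref{thm:projection}: up to a scalar, every $p$-closed vector field is the pullback of the coordinate field $\partial/\partial t$ along a generically finite map
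\[
(t,y_2,\dots,y_d)\colon X\dashrightarrow\bA^d
\]
which is tamely ramified along \emph{every} divisorial valuation, and whose branch divisor is tame over $\bA^{d-1}$ in the same sense. We can then induct on $d$ by projecting along $y_d$. The field $\partial/\partial t$ descends to $\bA^{d-1}$, and its position with respect to a branch $y_d=\beta$ is measured by the function $\partial\beta/\partial t$. So in dimension $d-1$ we again have a single vector field to resolve, together with finitely many functions.

To find the projection we use two linear systems: one for $t$, and one made of first integrals for the $y_j$. We shrink them as long as a certain intersection number drops by a large amount. Since the first integrals form a subfield of index $p$, this does not bound the local degrees in terms of $d$ alone. It bounds them by $C(d)\,p^{1-1/d}$, which is less than $p$ when $p$ is large, and this forces tameness.

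\begin{remark}[Earlier work]
Shrinking one linear system by inner projections until multiplicities are at most $d!$ is Albanese's method \cite{Alb24}, used by Abhyankar for threefolds \cite{Abh66,Cut09}. Induction on the dimension through a projection and its branch divisor comes from Bogomolov--Pantev \cite{BP96}, and the ideal used in Proposition~\ref{prop:ruled} is a form of the torific ideal of Abramovich--de Jong \cite{AdJ97}. The use of weighted blow-ups on multiplicative singularities, and the passage between rank one and corank one, follow \cite{Pos24}.

Theorem~\ref{thm:A} contains a weak resolution theorem for varieties in large characteristic, for which we claim no novelty. Resolution in large characteristic is the subject of a recent note of Perry and Schreieder \cite{PS26}; see also \cite{Ano26}. We have not been able to consult these two texts and use nothing from them, but they may well overlap with the part of our argument that ignores the foliation.
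\end{remark}

\begin{remark}[What is not proved]
Our modifications are not functorial, and need not be isomorphisms over the regular locus of $\sF$. For rank $r$ the same count leads to local degrees of order $p^{r(d-r)/d}$. The exponent is less than one only for $r\in\{1,d-1\}$, so the intermediate ranks remain open. For $d\leq3$ the results of \cite{Pos24} need no lower bound of the size of $p_d$.
\end{remark}

The article is organized as follows. Section~\ref{s:prelim} collects facts on toroidal varieties and local intersection numbers. We construct the tame projection in Section~\ref{s:projection}. We treat rank one in Section~\ref{s:rank1} and corank one in Section~\ref{s:corank1}.

\section{Preliminaries}\label{s:prelim}

\subsection{Conventions and notations}
\begin{enumerate}
\item Varieties are integral and quasi-projective over $k$. Points of varieties are closed unless stated otherwise. \emph{General} means belonging to a suitable dense open subset.
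\item A $1$-foliation is a saturated subsheaf of the tangent sheaf, stable under brackets and $p$-th powers. It is determined by its stalk at the function field $K$. It is \emph{regular} where the ambient space is regular and it is a sub-bundle. We refer to \cite{Pos24} for the basic theory.
\item A $1$-foliation of rank one is generated by some $D\in\Der_k(K)$ with $D^p\in K\cdot D$. Its field of constants $L=K^D$ has index $p$ in $K$, and the differentials of the elements of $L$ span the annihilator of $D$. A $1$-foliation of corank one is the kernel of $du$ for some $u\in K\setminus K^p$.
\item A finite extension of function fields is \emph{everywhere tame} if it is separable and the inertia group of every divisorial valuation in its Galois closure has order prime to $p$. This property passes to subextensions and composita.
\end{enumerate}

\subsection{Toroidal varieties}
A \emph{toroidal variety} is a normal variety $X$ with an open subset $X^\circ$, its \emph{interior}, such that the pair is \'etale-locally a toric variety with its torus. The sheaf $\Omega_X(\log)$ of logarithmic forms is locally free. A \emph{monomial} is a rational function, defined \'etale-locally, that is invertible on the interior. We use the following facts.
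\begin{itemize}
\item[(T1)] The normalized blow-up of a fractional ideal that is locally generated by monomials is toroidal, log \'etale over $X$, and has the same interior \cite{KKMS,Niz06}.
\item[(T2)] There is a projective log \'etale modification of $X$, with the same interior, that is regular with snc boundary \cite{Niz06,Wlo22}.
\item[(T3)] Let $X$ be regular with snc boundary, and let $U'\to X^\circ$ be connected, finite \'etale, and tame along the boundary. The normalization of $X$ in $U'$ is toroidal with interior $U'$, and is Kummer log \'etale over $X$. In the Galois case the stabilizers are abelian of order prime to $p$, and act trivially on monomials modulo units (Abhyankar's lemma, \cite[XIII, \S5]{SGA1}).
\item[(T4)] Let a finite group $\Gamma$ act on a projective toroidal variety $X$, freely on $X^\circ$. Assume that every stabilizer $\Gamma_x$ has order prime to $p$, and acts trivially both on the monomials at $x$ modulo units and on the stratum through $x$. Then $X/\Gamma$ is toroidal and $X\to X/\Gamma$ is log \'etale \cite[Th\'eor\`eme 3.2]{Ill14}.
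\end{itemize}

\begin{definition}
A foliation on a toroidal variety is \emph{log regular} if its intersection with the dual of $\Omega_X(\log)$ is a sub-bundle. A \emph{good compactification} of a foliated variety $U$ is a regular projective variety containing $U$ as the complement of an snc divisor, on which the foliation is log regular.
\end{definition}

Log regularity is preserved by log \'etale pullback. For a non-zero rational vector field $D$, let $\fj_X(D)$ be the fractional ideal obtained by contracting $\Omega_X(\log)$ with $D$. Then $D$ is log regular if and only if $\fj_X(D)$ is invertible.

If $X'\to X$ is log \'etale, then $\fj_{X'}(D)=\fj_X(D)\sO_{X'}$. If it is moreover finite and surjective, then log regularity descends. Indeed, if $\fj_{X'}(D)$ is invertible, it is generated along a given fiber by a single $g\in\fj_X(D)$, and then $g^{-1}\fj_X(D)\subset\sO_{X'}\cap k(X)=\sO_X$.

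\begin{lemma}\label{lem:domination}
Let $\sF$ be a foliation on a variety $X$. Suppose that every dense open subset of $X$ contains a dense open subset with a good compactification. Then for every closed $Z\subsetneq X$ there are $f$ and $E$ as in Theorem~\ref{thm:A} satisfying \textup{(a)}.
\end{lemma}
\begin{proof}
Embed $X$ in a projective space, outside all coordinate hyperplanes. Choose a dense open $U\subset X\setminus Z$ on which no coordinate vanishes and which has a good compactification. The ratios of the coordinates are monomials on it. Apply (T1) to the fractional ideal they generate, then (T2). We obtain a good compactification with a morphism to the closure of $X$, and we restrict it over $X$.
\end{proof}

\subsection{Local intersection numbers}
Let $\rho\colon X\to Y$ be a morphism of projective varieties, let $Z\subset X$ be a subvariety of dimension $r$, and let $h=(h_1,\dots,h_r)$ be sections of globally generated line bundles $L_i$. We call $T=Z\cap\{h=0\}$ the set of \emph{solutions} of $h$ on $Z$. The refined intersection class assigns a degree to each connected component of $T$. These degrees are non-negative, positive at isolated solutions, and add up to $Z\cdot L_1\cdots L_r$ \cite[\S\S 6.1, 7.1, 12.2]{Ful98}.

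For $b\in Y$, let $\nu_b(Z;h)$ be the number of isolated solutions outside $\rho^{-1}(b)$, counted with multiplicity. If $T\cap\rho^{-1}(b)$ is open in $T$, let $\lambda_b(Z;h)$ be the degree that it carries. Otherwise put $\lambda_b(Z;h)=\infty$. We extend both numbers additively to effective cycles $Z$. When $\lambda_b$ is finite we have
\begin{equation}\label{eq:budget}
\lambda_b(Z;h)\leq Z\cdot L_1\cdots L_r-\nu_b(Z;h).
\end{equation}
The number $\lambda_b$ is additive with respect to products in each $h_i$, and satisfies the projection formula.

\begin{lemma}\label{lem:families}
Suppose that $h=h(q)$ depends algebraically on a point $q$ of a smooth variety $Q$. We allow $h$ to be given only locally on $Q$, up to invertible linear changes.
\begin{enumerate}
\item $\lambda_b(Z;h(q))$ is upper semicontinuous in $(b,q)$.
\item For fixed $b$, the number $\nu_b(Z;h(q))$ is lower semicontinuous in $q$.
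\item Assume that $Q$ is projective and that $\lambda_b(Z;h(q))<p$ for all $(b,q)$. Then the residue field of any isolated solution over the generic point of $Q$ is everywhere tame over $k(Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $Z$ is a variety. The scheme of solutions $\sT\subset Z\times Q$ is proper over $Q$. So an open and closed subset of a fiber $\sT_q$ extends, over an \'etale neighbourhood of $q$, to an open and closed $\sT'\subset\sT$. The degree carried by the fibers of $\sT'$ is constant \cite[\S10.2]{Ful98}. Applied to the isolated solutions outside $\rho^{-1}(b)$, this gives (b).

Now assume that $\lambda_b$ is finite, and apply it to the solutions over $b$. The image of $\sT'$ in $Y\times Q$ is finite over a neighbourhood of $q$. The image of $\sT\setminus\sT'$ is closed and misses $(b,q)$. With non-negativity, this gives (a).

For (c), let $K'$ be the residue field in question. Over $\sO^h_{Q,q}$ the pieces $\sT'$ attached to the various $b$ cover $\sT$. Hence every factor of $K'\otimes_{k(Q)}\Frac\sO^h_{Q,q}$ has degree less than $p$, and in particular $K'/k(Q)$ is separable. Consider the normalization of $Q$ in the Galois closure. The stabilizer of each of its points embeds in a product of symmetric groups on fewer than $p$ letters. The inertia group of a valuation fixes its center pointwise, so it lies in such a stabilizer.
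\end{proof}

\section{Tame projections}\label{s:projection}

Throughout this section $U$ is a variety of dimension $d\geq2$ with function field $K$, and $p>p_d$. We fix a non-zero $p$-closed derivation $D$ of $K$ and put $L=K^D$.

\begin{theorem}\label{thm:projection}
There are $t\in K$ and $y_2,\dots,y_{d-1},y\in L$, and a non-constant monic separable polynomial $\Pi\in K_0[y]$ over $K_0=k(t,y_2,\dots,y_{d-1})$, such that:
\begin{enumerate}
\item $K/K_0(y)$ is finite and everywhere tame;
\item the splitting field of $\Pi$ is everywhere tame over $K_0$;
\item for every small enough dense open $S^\circ\subset\bA^{d-1}$, the map $(t,y_2,\dots,y_{d-1},y)$ makes a dense open subset of $U$ finite \'etale over $(S^\circ\times\bA^1)\setminus\{\Pi=0\}$.
\end{enumerate}
\end{theorem}

We use the constants
\[
n=2d+3,\qquad a=\lceil p^{1/d}\rceil,\qquad c=4(d+2)\,n\,d!\,a^{d-1}.
\]
We have $6<a\leq2p^{1/d}$ and $2^dd!\leq8n^{d-2}$, as well as $16(d+2)(d+5)\leq n^4$. Therefore
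\begin{equation}\label{eq:bound}
(d+5)\,n^{d+1}c\ \leq\ n^{2d+4}\,p^{1-1/d}\ <\ p.
\end{equation}

\subsection{Pairs of linear systems}
After shrinking $U$ and scaling $D$, we may assume that $U$ is affine with \'etale coordinates $x_1,\dots,x_d$, where $x_2,\dots,x_d\in L$ and $D=\partial_1$. Let $Y_0$ be the normalization of a projective closure of $\Spec(\sO(U)\cap L)$, and let $H_Y$ be the ample divisor at infinity. Let $X_0$ be the normalization of $Y_0$ in $K$, and let $H$ be the pullback of $H_Y$. Then $U=X_0\setminus H$ and $H^d=pH_Y^d$.

For $\phi=(v_0,v_1;w_0,\dots,w_{d-1})\in K^2\times L^d$ put
\[
\Jac(\phi)=(v_0\partial_1v_1-v_1\partial_1v_0)\cdot\det(w_i,\partial_2w_i,\dots,\partial_dw_i)_{0\leq i<d}.
\]
This is multilinear, and alternating in the $v_i$ and in the $w_i$. If $v_0w_0\neq0$ then
\begin{equation}\label{eq:jac}
\Jac(\phi)\,dx_1\wedge\dots\wedge dx_d=v_0^2w_0^d\cdot d\frac{v_1}{v_0}\wedge d\frac{w_1}{w_0}\wedge\dots\wedge d\frac{w_{d-1}}{w_0}.
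\end{equation}
We regard $\phi$ as a rational map to $P=\bP^1\times\bP^{d-1}$. If its entries are regular on $U$, it is defined and \'etale at the points of $U$ where $\Jac(\phi)\neq0$.

A \emph{pair} $(V,W)$ consists of finite-dimensional subspaces $V\subset\sO(U)$ and $W\subset\sO(U)\cap L$ such that the span $J$ of $\Jac(V^2\times W^d)$ is not zero. Let $U(V,W)\subset U$ be the open set where $J$ generates the unit ideal. The spaces $V$ and $W$ also generate the unit ideal there.

Let $X\to X_0$ be the normalized blow-up of the three fractional ideals generated by $V$, $W$ and $J$. Define Cartier divisors on $X$ by
\[
\sO_X(\VV)=V\sO_X,\qquad\sO_X(\WW)=W\sO_X,\qquad\sO_X(\JJ)=J\sO_X.
\]
They are base-point free, and we view the elements of $V,W,J$ as their sections. The variety $X$ contains $U(V,W)$, and the complement is the support of a reduced divisor $\Delta$. We put
\[
\MM=\VV+\WW+\JJ,\qquad\Phi(V,W)=(\Delta+2\MM)\cdot\VV\cdot\WW^{d-2}\geq0.
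\]
By the projection formula, $\Phi$ can be computed on any higher normal model, using the reduced preimage of $\Delta$.

\begin{lemma}\label{lem:stable}
There is a pair $(V,W)$ with the following property. For all subspaces $V'\subset V$ and $W'\subset W$ of codimension at most $d+2$, the couple $(V',W')$ is a pair and
\[
\Phi(V',W')\geq\Phi(V,W)-c.
\]
\end{lemma}
\begin{proof}
For $m\gg0$ put $V_0=H^0(X_0,mH)$, $W_0=H^0(Y_0,amH_Y)$ and $\delta=m^dH^d/d!$. Then $\dim V_0\sim\delta$ and $\dim W_0\sim a^d\delta/p\geq\delta$. Choose $e$, independent of $m$, such that multiplication by $x_j$ and the derivation $\partial_j$ increase poles by at most $eH$.

Let $V\subset V_0$ and $W\subset W_0$ have codimension at most $\delta/3$. The space of those $v\in H^0(X_0,(m-e)H)$ with $v\in V$ and $x_1v\in V$ has dimension at least $\delta/3-o(\delta)>0$. So $x_1$ is a ratio of two elements of $V$. In the same way each of $x_2,\dots,x_d$ is a ratio of two elements of $W$. Hence the vectors $(v,\partial_1v)$ span $K^2$ and the vectors $(w,\partial_2w,\dots,\partial_dw)$ span $K^d$. Thus $(V,W)$ is a pair.

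For $(V_0,W_0)$ we have $\Delta\leq H$ and $\JJ\leq(2m+dam+de)H$. Since $a>6$, we get for $m\gg0$
\[
\Phi(V_0,W_0)\leq\big((2d+2)a+6+o(1)\big)a^{d-2}m^dH^d<n\,a^{d-1}d!\,\delta=\frac{c\,\delta}{4(d+2)}.
\]
Starting from $(V_0,W_0)$, pass to subspaces of codimension at most $d+2$ whenever this lowers $\Phi$ by more than $c$. There are fewer than $\delta/(4(d+2))$ such steps, so the codimensions stay below $\delta/4$. As $\delta/4+d+2\leq\delta/3$, all the couples involved are pairs. The process stops at the required pair.
\end{proof}

We fix such a pair, with its model $X$, for the rest of the section. Let $\rho\colon X\to Y$ be the morphism defined by $W$, onto its image.

\subsection{Linear projections at a point}
To a tuple $\phi=(v;w)$ we attach three systems of equations:
\begin{align}
v_1=w_2=\dots=w_{d-1}=w_1&=0\quad\text{on }X,\tag{S1}\\
v_1=w_2=\dots=w_{d-1}=\Jac(\phi)&=0\quad\text{on }X,\tag{S2}\\
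v_1=w_2=\dots=w_{d-1}&=0\quad\text{on }\Delta.\tag{S3}
\end{align}
The first describes a fiber of $\phi$. The other two describe the ramification points and the boundary points over a line of $P$. For $\phi\in V^2\times W^d$ the three intersection numbers add up to
\[
N=(\WW+\JJ+\Delta)\cdot\VV\cdot\WW^{d-2}.
\]

\begin{remark}[General position]\label{rmk:gp}
At every point $x\in X$ some section $\Jac(\phi)$ does not vanish. After a change of bases we may assume that $v_1,w_1,\dots,w_{d-1}$ vanish at $x$. So for each system, the tuples having a given point as a solution form a subset whose codimension is the number of equations. By a dimension count, a general tuple has finitely many solutions, and they lie in any prescribed dense open subsets of $X$ and of the components of $\Delta$.
\end{remark}

Fix $b\in Y$. Let $W_b\subset W$ be the hyperplane of sections vanishing at $b$, and put
\[
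\sH_b=V^2\times W\times W_b^{d-1}.
\]
For $\phi\in\sH_b$, let $\nu(\phi)$ be the sum of the numbers $\nu_b$ of the three systems. We say that $\phi$ is \emph{good} if $\nu(\phi)\geq N-c$. This is an open condition by Lemma~\ref{lem:families}(b).

\begin{lemma}\label{lem:codim2}
The tuples that are not good form a subset of codimension at least two in $\sH_b$.
\end{lemma}
\begin{proof}
\textsc{Step 1.} \emph{Let $V'\subset V$ and $W'\subset W_b$ have codimension at most $d+2$ in $V$ and $W$. Then a general $\phi\in V'^2\times W'^d$ is good.}

We use primes for the data of $(V',W')$, and work on a common model $X'\to X$. The differences $\VV-\VV'$, $\WW-\WW'$ and $\JJ-\JJ'$ are effective, and the support of $\WW-\WW'$ contains the preimage of $b$. Write $\gamma=\VV\cdot\WW^{d-2}$ and $\gamma'=\VV'\cdot\WW'^{d-2}$.

Let $\Delta^\circ$ be the sum of the components of $\Delta'$ that are not in the support of $\MM-\MM'$. They lie over $\Delta$, because a divisor centered in $U(V,W)\setminus U(V',W')$ appears in $\JJ-\JJ'$. If such a component $E$ is exceptional over $X$, then $0\leq E\cdot\gamma'\leq E\cdot\gamma=0$.

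Apply Remark~\ref{rmk:gp} to $(V',W')$, on $X'$ and on the remaining components of $\Delta^\circ$. The solutions of a general $\phi$ lie outside the support of $\MM-\MM'$, at points where $X'\to X$ is an isomorphism. They are therefore counted by $\nu(\phi)$, and
\[
\nu(\phi)\geq\nu':=(\WW'+\JJ'+\Delta^\circ)\cdot\gamma'.
\]
On the other hand $\Delta'\leq\Delta^\circ+\MM-\MM'$. Since the bold divisors are nef, we obtain
\[
\Phi(V',W')\leq(\Delta^\circ+\MM'+\MM)\cdot\gamma'\leq\nu'+(\VV+\MM)\cdot\gamma.
\]
As $\Phi(V,W)=N+(\VV+\MM)\cdot\gamma$, Lemma~\ref{lem:stable} gives $\nu'\geq N-c$.

\medskip
\textsc{Step 2.} \emph{Conclusion.} Let $\tilde X\to X$ be the blow-up of the base ideal of $W_b$. It is an isomorphism outside $\rho^{-1}(b)$. On $\tilde X$ we view $w_1,\dots,w_{d-1}$ as sections of the line bundle generated by $W_b$. This defines transforms of the three systems, on $\tilde X$ and on the strict transforms of the components of $\Delta$ not contained in $\rho^{-1}(b)$.

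On each of these varieties choose an ample divisor containing all the points over $b$. Let $\sD\subset\sH_b$ be the closed set of tuples for which some transformed system has a solution on the chosen divisor. Every $d$-dimensional subspace of $W$ has a basis in $W\times W_b^{d-1}$. So the argument of Remark~\ref{rmk:gp} applies to the transformed systems, and $\sD\neq\sH_b$.

For $\phi\notin\sD$ the transformed systems have finitely many solutions, and none over $b$. Thus $\nu(\phi)$ is a sum of intersection numbers that does not depend on $\phi$. The good locus is open, and non-empty by Step 1, so every $\phi\notin\sD$ is good.

It remains to find a good tuple in each irreducible component of $\sD$. The set $\sD$ is a union of closed cones $\sD_x$, each consisting of the tuples for which a given point $x\in\tilde X$ solves a given system. The multilinear form $\phi\mapsto\Jac(\phi)(x)$ on $V^2\times W^d$ is the product of a decomposable $2$-form on $V$ and a decomposable $d$-form on $W$. Indeed, this holds for $x\in U(V,W)$ and is a closed condition.

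Let $V'$ consist of the elements in the kernel of the first form that vanish at $x$. Let $W'$ consist of the elements of $W_b$ in the kernel of the second form whose transforms vanish at $x$. The codimensions in $V$ and $W$ are at most $3$ and $d+2$. The cone $\sD_x$ is stable under translation by $V'^2\times W'^d$, so each of its irreducible components contains $V'^2\times W'^d$.

By Step 1, $\sD$ is therefore a union of irreducible sets that contain good tuples. Take a point lying on just one component of $\sD$. Such an irreducible set through that point lies in that component, which thus contains a good tuple.
\end{proof}

Now fix a general $\phi=(v;w)\in\sH_b$. For $\tau=(\tau_0:\tau_1)\in\bP^1$ put $v_\tau=\tau_0v_1-\tau_1v_0$, and let $I=\{v_\tau=0\}\subset X\times\bP^1$. The base scheme $\Sigma=\{v_0=v_1=0\}$ has codimension two in $X$ and in $\Delta$. Hence $I$ is a variety and $\varepsilon\colon I\to X$ is birational. Consider the effective $(d-1)$-cycle
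\[
R=I\cdot\big((\Delta+\dv\Jac(\phi))\times\bP^1\big)=\varepsilon_*^{-1}\Delta+\varepsilon^*\dv\Jac(\phi).
\]
The generic points of $\Sigma$ lie in $U(V,W)$, where $\Jac(\phi)\in(v_0,v_1)$. So we have an inequality of cycles
\begin{equation}\label{eq:sigma}
\Sigma\times\bP^1\leq R.
\end{equation}
We write $\lambda_{b,\tau}$ for local intersection numbers relative to $I\to Y\times\bP^1$. On the open set $\{w_0\neq0\}\subset I$, which contains all the points over $b$, we have the morphism
\[
\pi=(\tau,w_1/w_0,\dots,w_{d-1}/w_0)
\]
to $\bP^1\times\bA^{d-1}\subset P$. For $q=(\tau,0)$ let $P_q=\Spec\sO^h_{P,q}$.

\begin{lemma}\label{lem:local}
For every $\tau\in\bP^1$, the part of $\pi^{-1}(q)$ over $b$ is the closed fiber of an open and closed subscheme $I_q\subset\pi^{-1}(P_q)$ that is proper over $P_q$. The degree $e_q$ of $I_q\to P_q$ is at most $c$. The divisor $B_q=\pi_*(R|_{I_q})$ has multiplicity at most $c$ at $q$.
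\end{lemma}
\begin{proof}
Since $(V,W_b)$ is a pair, the equations $w_1=\dots=w_{d-1}=\Jac(\phi)=0$ impose $d$ conditions on $\sH_b$ at each point of $U(V,W_b)$. By a dimension count, $\phi$ is \'etale at all but finitely many points of $\{w_1=\dots=w_{d-1}=0\}\setminus\rho^{-1}(b)$. So every $v_\tau$ has finitely many zeros on this set. The image of $I$ in $Y\times\bP^1$ is therefore quasi-finite over $P$ at $(b,\tau)$, if it contains this point. Over $P_q$ it has a finite open and closed local piece at $(b,\tau)$, and we let $I_q$ be the preimage of that piece.

A one-dimensional family of changes of basis suffices to put every $v_\tau$ in the position of $v_1$. As $\phi$ is general, all the resulting tuples are good by Lemma~\ref{lem:codim2}. So we may assume that $v_\tau=v_1$ and that $\phi$ is good. It remains good after a general linear change of $w_1,\dots,w_{d-1}$, which we now make. For $i=1,2,3$ let $\delta_i\geq0$ be the right-hand side of \eqref{eq:budget} for the system (S$i$). Then $\delta_1+\delta_2+\delta_3\leq c$, and
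\[
e_q=\lambda_b(X;v_1,w_1,\dots,w_{d-1})\leq\delta_1<p.
\]

Write $R=R^v+R^h$, where $R^v$ collects the components contained in fibers of $I\to\bP^1$. Write $B_q=B^v_q+B^h_q$ accordingly, and let $z_0$ be a linear form on $\bP^1$ vanishing at $\tau$.

Let $E$ be a component of $R^v$ that contributes to $B^v_q$. It is a prime divisor of $X$, of some multiplicity $m_E$ in $\dv v_1$. Since $e_q<p$, the map $\pi$ is tamely ramified along $E$, with separable residue extension. So its Jacobian determinant has order $m_E-1$ along $E$. By \eqref{eq:jac}, $\sO_X(\JJ)$ embeds in $\omega_X(2\VV+d\WW)$, so $E$ has coefficient at most $m_E-1$ in $\dv\Jac(\phi)$. Its coefficient in $R$ is then at most $m_E$. It follows that $B^v_q\leq e_q\cdot\dv z_0$, so $B_q^v$ has multiplicity at most $\delta_1$.

The closure of $\pi(R^h)$ contains no fiber of $P\to\bP^1$. So it does not contain the general line $\ell=\{z_0=w_2=\dots=w_{d-1}=0\}$ through $q$. By the projection formula,
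\[
\operatorname{mult}_qB^h_q\leq(B^h_q\cdot\ell)_q=\lambda_{b,\tau}(R^h;z_0,w_2,\dots,w_{d-1})<\infty.
\]
These equations have total intersection number zero, and no isolated solution, on $R^v$. So on $R^h$ their total intersection number is $(\Delta+\JJ)\cdot\VV\cdot\WW^{d-2}$, and they retain all the isolated solutions of (S2) and (S3) with their multiplicities. By \eqref{eq:budget}, the multiplicity of $B^h_q$ is at most $\delta_2+\delta_3$.
\end{proof}

\subsection{General projections}
The projection of Lemma~\ref{lem:local} depends on $b$. To treat all points at once we pass to the larger space
\[
\sH=(V^nW^n)^2\times(W^n)^d,
\]
where $V^nW^n$ and $W^n$ now denote spans of products in $K$. By the chain rule, the Jacobians of elements of $\sH$ are sections of
\[
\sO_X\big(\JJ+(2n-2)\VV+(2n+dn-d)\WW\big).
\]
They generate this line bundle, as one sees by multiplying a tuple of $V^2\times W^d$ by common factors. So the systems (S1)--(S3) are defined on $\sH$, and Remark~\ref{rmk:gp} holds for them. For $\theta\in\sH$, let $\Lambda_b(\theta)$ be the sum of the numbers $\lambda_b$ of the three systems.

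\begin{lemma}\label{lem:veronese}
For each $b\in Y$, the closed cone $\{\theta\in\sH\mid\Lambda_b(\theta)\geq p\}$ has codimension at least $n-2$.
\end{lemma}
\begin{proof}
We use twice the following fact: the codimension of a closed cone in a vector space is at least that of its preimage under a linear map.

\medskip
\textsc{Step 1.} \emph{Reduction to self-maps of $P$.} Let $\phi=(v;w)$ be as in Lemma~\ref{lem:local}. Let $\sH_P$ be the space of tuples $\psi=(F_0,F_1;G_0,\dots,G_{d-1})$ of forms on $P$, with $F_i$ of bidegree $(n,n)$ and $G_j$ of bidegree $(0,n)$. Then $\psi\mapsto\psi\circ\phi$ is a linear map $\sH_P\to\sH$.

Define $\Jac(\psi)$ by the same formula as before, in affine coordinates on $P$, and homogenize it. It has degree $2n-2$ on the factor $\bP^1$, and
\[
\Jac(\psi\circ\phi)=\Jac(\phi)\cdot\big(\Jac(\psi)\circ\phi\big).
\]
A form $F$ on $P$ defines a section $F(\tau,w)$ on $I$, which we still denote by $F$. If $F$ has degree $j$ on $\bP^1$, then $\varepsilon^*(F\circ\phi)$ is the product of $F$ and the $j$-th power of an equation of $\Sigma\times\bP^1$. In particular $\varepsilon_*\dv F_1=\dv(F_1\circ\phi)$, and likewise on each component of $\Delta$. Put
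\begin{align*}
\Lambda_{b,\tau}(\psi)={}&(2n-1)\,\lambda_{b,\tau}(R;F_1,G_2,\dots,G_{d-1})\\
&+\lambda_{b,\tau}(I;G_1\Jac(\psi),F_1,G_2,\dots,G_{d-1}).
\end{align*}
Assume that $F_1$ does not vanish identically on $\bP^1\times\{0\}$, which excludes a subspace of codimension $n+1$. Then $\Lambda_{b,\tau}(\psi)\neq0$ for at most $n$ values of $\tau$. The projection formula and \eqref{eq:sigma} give
\begin{equation}\label{eq:sum}
\Lambda_b(\psi\circ\phi)\leq\sum_\tau\Lambda_{b,\tau}(\psi).
\end{equation}

\medskip
\textsc{Step 2.} \emph{For each $\tau$, the closed cone $\{\psi\mid\Lambda_{b,\tau}(\psi)>(d+5)n^dc\}$ has codimension at least $n-1$ in $\sH_P$.}

Choose affine coordinates $z_0$ on $\bP^1$ and $z_1,\dots,z_{d-1}$ on $\bP^{d-1}$, centered at $q=(\tau,0)$. Fix a hypersurface of $P_q$ containing the image of the support of $R|_{I_q}$. Multiply each $z_j$ by a general constant. Then the tangent cone of this hypersurface contains no vector whose coordinates are all roots of unity of order less than $n$.

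To a polynomial $g(z)=g_1z+\dots+g_{n-1}z^{n-1}$ associate the tuple $\psi_g$ given by
\begin{gather*}
F_0=G_0=g(z_1),\qquad G_1=z_1g(z_1),\\
F_1=g(z_0)-g(z_1),\qquad G_j=g(z_j)-g(z_1)\quad(2\leq j<d).
\end{gather*}
The map $g\mapsto\psi_g$ is linear. So it suffices to show that $\Lambda_{b,\tau}(\psi_g)\leq(d+5)n^dc$ for every $g\neq0$.

Let $r<n<p$ be the order of $g$ at $0$. Then $g$ is the $r$-th power of a henselian local parameter. Hence the curve $\{F_1=G_2=\dots=G_{d-1}=0\}\subset P_q$ consists of $r^{d-1}$ smooth branches, each of multiplicity one. Their tangent lines are $\{z_j=\zeta_jz_1\mid j\neq1\}$ with $\zeta_j^r=1$. By the choice of coordinates, each branch meets the fixed hypersurface only at $q$, and meets $B_q$ with multiplicity $\operatorname{mult}_qB_q\leq c$.

The determinant defining $\Jac(\psi_g)$ is block triangular, and we find
\[
G_1\Jac(\psi_g)=z_1\,g(z_1)^4\prod_{j\neq1}g'(z_j).
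\]
On each branch this has order $1+4r+(d-1)(r-1)\leq(d+3)r$. By the projection formula for $I_q\to P_q$ and Lemma~\ref{lem:local},
\[
\Lambda_{b,\tau}(\psi_g)\leq r^{d-1}\big((2n-1)c+(d+3)\,r\,e_q\big)\leq(d+5)n^dc.
\]

\medskip
\textsc{Step 3.} \emph{Conclusion.} By Lemma~\ref{lem:families}(a), the cones of Step 2 are the fibers of a closed subset of $\bP^1\times\sH_P$. So their union has codimension at least $n-2$. Outside this union and the subspace excluded in Step 1, the inequalities \eqref{eq:sum} and \eqref{eq:bound} give $\Lambda_b(\psi\circ\phi)\leq(d+5)n^{d+1}c<p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:projection}]
Let $\theta=(t_0,t_1;s_0,\dots,s_{d-1})\in\sH$ be general, and put
\[
t=t_1/t_0,\qquad y_j=s_j/s_1\quad(2\leq j<d),\qquad y=s_0/s_1.
\]
Then $K_0(y)$ is the function field of $P$. The field $K_0$ is that of $Q=\bP^1\times\bP^{d-2}$, which parametrizes the lines $\{\tau\}\times\ell\subset P$ with $\ell$ passing through $(1:0:\dots:0)$.

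The flags formed by such a line and a point on it make up a variety of dimension $d$. Choose a constructible $d$-dimensional family of changes of bases that brings each flag to the position used in (S1)--(S3). By Lemma~\ref{lem:families}(a) and Lemma~\ref{lem:veronese}, the tuples with $\Lambda_b\geq p$ for some $b$ form a closed set of codimension at least $n-2-d=d+1$. So for our general $\theta$ we have $\Lambda_b<p$ for all $b$ and all flags.

By Remark~\ref{rmk:gp}, the systems have finitely many solutions for the standard flag, hence also for the generic one. Lemma~\ref{lem:families}(c), applied to (S1) over $P$, gives (a). Applied to (S2) and (S3) over $Q$, it shows that their solutions in $X\otimes_kK_0$ have residue fields that are everywhere tame over $K_0$.

The map $(s_0:s_1)$ is defined at each of these solutions. Otherwise all the $s_j$ vanish there, since $s_j=y_js_1$ for $j\geq2$. But the common zeros of the $s_j$ are finitely many $k$-points of $X$, at which $t_0$ and $t_1$ do not both vanish. Such points do not lie on the generic member of the pencil $\langle t_0,t_1\rangle$.

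Let $U^\circ=X\setminus(\Delta\cup\{\Jac(\theta)=0\})\subset U$. It is \'etale over $P$. So $U^\circ\times_P\bA^1_{K_0}$ is a dense open subset of the normalization of $\Spec K_0[y]$ in $K$. Each of the finitely many missing points is a place of $K/K_0$ whose center on $X\otimes_kK_0$ is a solution of (S2) or (S3). By the previous paragraph, the value of $y$ at this place lies in the residue field of the center. It therefore generates an everywhere tame extension of $K_0$.

Let $\Pi$ be the product of the distinct minimal polynomials of these values and of $0$. Then (b) holds. Moreover $U^\circ$ is finite \'etale over $\bA^1_{K_0}\setminus\{\Pi=0\}$, and (c) follows by spreading out.
\end{proof}

\section{Resolution in rank one}\label{s:rank1}

\subsection{Adding one variable}
The next statement holds in every characteristic.

\begin{proposition}\label{prop:ruled}
Let $S$ be a good compactification of a variety $S^\circ$ for a vector field $D$ that is regular and nowhere zero on $S^\circ$. Let $S'^\circ\to S^\circ$ be a connected finite \'etale Galois cover with group $\Gamma$, tame along the boundary of $S$. Let $\{\beta_1,\dots,\beta_l\}\subset\sO(S'^\circ)$ be a non-empty $\Gamma$-stable set. Assume that the differences $\beta_i-\beta_j$ $(i\neq j)$ are invertible, and that each $D\beta_i$ is zero or invertible. Extend $D$ to $S^\circ\times\bA^1_y$ by $Dy=0$. Then
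\[
P^\circ=(S^\circ\times\bA^1)\setminus\Big\{\prod_i(y-\beta_i)=0\Big\}
\]
has a good compactification.
\end{proposition}
\begin{proof}
\textsc{Step 1: An equivariant toroidal model.} Let $S'$ be the normalization of $S$ in $S'^\circ$, as in (T3). Put $C^\circ=P^\circ\times_{S^\circ}S'^\circ$ and
\[
A_i=\{1,\ y-\beta_i\}\cup\{\beta_j-\beta_{j'}\mid j\neq j'\},\qquad A=\bigcup_iA_i.
\]
Embed $C^\circ$ in the product of $S'$ with copies of $\bP^1$, using all ratios of elements of $A$. Let $C$ be the normalization of the closure. It is projective, and $\Gamma$ acts on it. Define a model $P_i$ of $k(C)$ in the same way using $A_i$. It is a blow-up as in (T1) of $S'\times\bP^1$, with coordinate $y-\beta_i$ and interior $S'^\circ\times\mathbb{G}_m$.

At each point of $C$ the elements of $A$ are totally ordered by divisibility. So $C$ is covered by the open sets $C_i$ where every $y-\beta_j$ divides $y-\beta_i$. Equivalently, every $y-\beta_j$ generates the fractional ideal $(y-\beta_i,\beta_i-\beta_j)$, which is already invertible on $P_i$. This condition defines an open subset of $P_i$ with preimage $C_i$. On that subset all ratios of elements of $A$ are morphisms to $\bP^1$. Hence $C_i\to P_i$ is an open immersion.

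It follows that $C$ is toroidal with interior $C^\circ$, and that on $C_i$
\begin{equation}\label{eq:split}
\Omega_C(\log)=\big(\Omega_S(\log)\otimes\sO_C\big)\oplus\sO_C\cdot d\log(y-\beta_i).
\end{equation}
The ideal $\fj_S(D)$ is locally generated by a monomial $\mu$. Therefore on $C_i$
\[
\fj_C(D)=\Big(\mu,\ \frac{D\beta_i}{y-\beta_i}\Big)
\]
is generated by monomials. We replace $C$ by the normalized blow-up of this $\Gamma$-stable ideal, and $C_i$ by its preimage. Then \eqref{eq:split} still holds, and $D$ is log regular on $C$.

\medskip
\textsc{Step 2: The stabilizers.} Let $x\in C_i$. By (T3), $\Gamma_x$ is abelian of order prime to $p$. The monomials at $x$ are generated, modulo units, by those of $S'$ and by $y-\beta_i$. For $g\in\Gamma_x$, the functions $y-\beta_i$ and $y-g\beta_i$ divide each other at $x$. So $\Gamma_x$ acts trivially on monomials modulo units. By \eqref{eq:split}, it acts trivially on a hyperplane of $\Omega_C(\log)\otimes k(x)$. Let $\chi$ be the character by which it acts on the quotient.

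The group $1+\fm_x\sO^h_{C,x}$ is uniquely divisible by $|\Gamma_x|$. So every monomial is a unit times a semi-invariant. We may thus choose an equivariant \'etale chart
\[
(C,x)\longrightarrow\Spec k[\Xi][u_1,\dots,u_s],
\]
where $\Xi$ is the monoid of regular monomials at $x$ modulo units, and $\Gamma_x$ acts diagonally. If $\chi=1$, all the $u_j$ are invariant and the hypotheses of (T4) hold at $x$. Otherwise we may assume that $u=u_1$ has character $\chi$ and that the other $u_j$ are invariant.

\medskip
\textsc{Step 3: Torification.} Let $\omega=\det\Omega_C(\log)$, and let $\kappa\colon C\to C/\Gamma$ be the quotient. Let $\sI\subset\sO_C$ be the image of $\kappa^*\big((\kappa_*\omega^{-1})^\Gamma\big)\otimes\omega$. This ideal is $\Gamma$-stable, and $\sI\sO^h_{C,x}$ is generated by the semi-invariants of character $\chi$. So it is the unit ideal if $\chi=1$, in particular on $C^\circ$.

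If $\chi\neq1$, then in our chart $\sI=(u)+\mathfrak a$, where $\mathfrak a$ is generated by the elements of $\Xi$ of character $\chi$. We have $\mathfrak a\neq0$ because $\{u=0\}$ meets the interior. The normalized blow-up $C'\to C$ of $\sI$ has two kinds of charts.
\begin{itemize}
\item Suppose that $\sI\sO_{C'}$ is generated by $m\in\Xi$ of character $\chi$. The chart is the product of a toric variety with the affine space with invariant coordinates $u/m,u_2,\dots,u_s$.
\item Suppose that $\sI\sO_{C'}$ is generated by $u$. Then $u$ divides an element of $\Xi$, so it is invertible over $C^\circ$. The chart is the product of a toric variety with the affine space with invariant coordinates $u_2,\dots,u_s$.
\end{itemize}
In both cases the preimage of $C^\circ$ is the torus times the affine space, and $\Gamma_x$ acts through the torus. So $C'$ is toroidal with interior $C^\circ$, and it satisfies the hypotheses of (T4).

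We check that $D$ is still log regular. Rescale it to a semi-invariant vector field $\xi$ with $\fj_C(\xi)=\sO_C$ near $x$. If $\xi$ is invariant, then $\xi(u)\in\sI$. If it is not, then its contraction with every invariant logarithmic form vanishes at $x$, so $\xi(u)$ is a unit. Let $\eta$ be the generator of $\sI\sO_{C'}$ on one of the charts. Then $\Omega_{C'}(\log)$ is generated by $\Omega_C(\log)$ and $du/\eta$. Hence $\fj_{C'}(\xi)=(1,\xi(u)/\eta)$, which is invertible in both cases.

By (T4), $C'/\Gamma$ is a projective toroidal variety with interior $P^\circ$, and log regularity descends to it. We conclude by (T2).
\end{proof}

\subsection{Schematic resolution}\label{ss:rank1}

\begin{theorem}\label{thm:rank1}
Let $U$ be a variety of dimension $d$ with a $1$-foliation of rank one, and assume $p>p_d$. Then some dense open subset of $U$ has a good compactification.
\end{theorem}
\begin{proof}
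We use induction on $d$. For $d=1$ the smooth projective model works. For $d\geq2$, apply Theorem~\ref{thm:projection} to a generator $D$. As $K/K_0(y)$ is separable we have $Dt\neq0$, and we rescale $D$ so that $Dt=1$. Then $D$ restricts to the $p$-closed derivation $\partial/\partial t$ on $K_0(y)$ and on $K_0$.

Let $\beta_i$ be the roots of $\Pi$. Choose $S^\circ\subset\bA^{d-1}$ so small that Theorem~\ref{thm:projection}(c) holds, that the splitting field of $\Pi$ defines a finite \'etale cover $S'^\circ\to S^\circ$, and that the $\beta_i$ satisfy the hypotheses of Proposition~\ref{prop:ruled}. Since $p>p_{d-1}$, we may shrink $S^\circ$ further so that it has a good compactification $S$. The cover $S'^\circ$ is tame along the boundary of $S$ by Theorem~\ref{thm:projection}(b).

Proposition~\ref{prop:ruled} now gives a good compactification $\bar P$ of $P^\circ$. A dense open subset $U'\subset U$ is finite \'etale over $P^\circ$. It is tame along the boundary of $\bar P$ by Theorem~\ref{thm:projection}(a). Applying (T3) and then (T2), we obtain a good compactification of $U'$.
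\end{proof}

\begin{lemma}\label{lem:coordinates}
Let $X$ be regular with snc boundary $E$, let $\sF$ be a log regular $1$-foliation of rank one, and let $x\in X$. There are local parameters $x_1,\dots,x_d$ at $x$, including equations of the components of $E$ through $x$, such that $\sF\cap T_X(-\log E)$ is generated by
\[
\partial_1\qquad\text{or by}\qquad\sum_i\lambda_ix_i\partial_i\quad\text{with }\lambda_i\in\bF_p\text{ and }\lambda_1=1.
\]
In the second case a generator has non-zero residue at $x$ along some component of $E$, and $x_1$ can be any equation of any such component.
\end{lemma}
\begin{proof}
Let $\xi$ be a generator. There is a function $g$, either a unit or an equation of a component of $E$, such that $\xi(g)/g$ is a unit. We take $g$ to be a unit if $\xi(\fm_x)\not\subset\fm_x$; otherwise it cannot be one. Rescale $\xi$ so that $\xi(g)=g$. As $\xi^p$ is proportional to $\xi$, we get $\xi^p=\xi$.

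So $\sO_{X,x}$ is the direct sum of the eigenspaces of $\xi$, with eigenvalues in $\bF_p$. The ideal of each component of $E$ is stable, hence generated by an eigenfunction. If $\xi(\fm_x)\subset\fm_x$, complete these generators to a system of parameters consisting of eigenfunctions, with $x_1=g$.

Otherwise every eigenfunction is a constant of $\xi$ times a power of the unit $g$. Then $\fm_x$ is generated by $x_1=g-g(x)$ and by constants of $\xi$, and the equations of $E$ can be chosen among these constants. In such coordinates $\xi=g\partial_1$.
\end{proof}

Theorem~\ref{thm:rank1}, Lemma~\ref{lem:domination} and Lemma~\ref{lem:coordinates} prove Theorem~\ref{thm:A} in rank one.

\subsection{Stacky resolution}\label{ss:stack1}
In rank one, a single weighted blow-up now suffices. We refer to \cite{QR} and \cite[\S2.4]{Pos24} for weighted blow-ups and their charts.

\begin{proof}[Proof of Theorem~\ref{thm:B} in rank one]
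By Theorem~\ref{thm:A} we may assume that $(X,E,\sF)$ is as in Lemma~\ref{lem:coordinates}. At a singular point of $\sF$ we are in the second case, with at least two non-zero $\lambda_i$, and
\[
\Sing(\sF)=\{x_i=0\text{ for all }i\text{ with }\lambda_i\neq0\}.
\]
So $\Sing(\sF)$ is regular. Let $Z$ be one of its connected components. For a component $E_1$ of $E$, the points of $Z\cap E_1$ with non-zero residue along $E_1$ form an open and closed subset of $Z$, as the coordinates show. We fix $E_1$ for which this subset is all of $Z$. Along $Z$ we only use coordinates in which $x_1$ is an equation of $E_1$.

Give $x_i$ the weight $l_i\in\{0,\dots,p-1\}$ that lifts $\lambda_i$. Let $\sI_m$ be the ideal generated by the monomials in the $x_i$ of weight at least $m$. We claim that it does not depend on the coordinates. Let $x'_i$ be other such coordinates at the same point, with weights $l'_i$, and write $x_1'=ux_1$ with $u$ a unit. The function $x_i'/x_1'^{\,l_i'}$ is a constant of $\sF$. So $u^{-l_i'}x_i'$ is an eigenfunction of $\sum_j\lambda_jx_j\partial_j$ with eigenvalue $l_i'$. Every monomial in its expansion has weight congruent to $l'_i$ modulo $p$, hence at least $l'_i$. Thus $\sI'_m\subset\sI_m$, and the claim follows by symmetry.

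Coordinates at a point of $Z$ give coordinates at nearby points of $Z$, after translating those of weight zero. So the $\sI_m$ glue to a Rees algebra on $X$, trivial outside $\Sing(\sF)$. The non-zero weights are prime to $p$, so its weighted blow-up $\sX'\to X$ is a regular tame Deligne--Mumford stack, proper and birational over $X$.

The charts of $\sX'$ are given by $x_i=s^{l_i}$ and $x_j=s^{l_j}z_j$ for $j\neq i$, where $l_i\neq0$. There $\sum_j\lambda_jx_j\partial_j=s\,\partial/\partial s$. So the pullback of $\sF$ is generated by $\partial/\partial s$, and is regular.
\end{proof}

\section{Resolution in corank one}\label{s:corank1}

Let $K$ be a function field of dimension $d\geq2$, assume $p>p_d$, and let $\sF=\ker(du)$ with $u\in K\setminus K^p$. Put $K_1=K(u^{1/p})$ and $\sG=\Der_K(K_1)$. Then $\sG$ is a $1$-foliation of rank one on $K_1$ with field of constants $K$. The field of constants of $\sF$ is $K^p(u)=K_1^p$.

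\subsection{Schematic resolution}\label{ss:corank1}
We use the following theorem of W{\l}odarczyk \cite[Theorem 1.0.1]{Wlo22}. Every \'etale-locally toric variety has a projective resolution that is an isomorphism over the regular locus and commutes with smooth morphisms. In particular the resolution of a toric variety is equivariant for the torus, hence toric.

\begin{theorem}\label{thm:corank1}
Every variety $U$ with function field $K$ has a dense open subset with a good compactification for $\sF$.
\end{theorem}
\begin{proof}
We may assume that $U$ and $\sF$ are regular. The normalization $U_1$ of $U$ in $K_1$ is homeomorphic to $U$. By Theorem~\ref{thm:rank1}, after shrinking $U$ it has a good compactification $X_1$ for $\sG$. The quotient $\bar X=X_1/\sG$ is projective and contains $U$ as the complement of a Cartier divisor.

The coordinates of Lemma~\ref{lem:coordinates} give \'etale maps from open subsets of $X_1$ to $\bA^d$. They induce \'etale maps on the quotients \cite[\S3.2]{Pos24}. So $\bar X$ is locally \'etale over the toric variety with ring
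\[
k[x_1^p,x_2,\dots,x_d]\qquad\text{or}\qquad k\Big[\mathbf x^{\mathbf a}\ \Big|\ \sum\lambda_ia_i=0\Big],
\]
and $\bar X\setminus U$ corresponds to a union of toric divisors. In both cases the character $x_1^p$ lies in $K_1^p\setminus K^p$. Hence $\sF$ is the kernel of its differential.

Let $X'\to\bar X$ be W{\l}odarczyk's resolution, and put $E=X'\setminus U$. Then $X'$ is locally \'etale over a regular toric variety. In toric coordinates $z_i$, the divisor $E$ is a union of coordinate hyperplanes and $\sF$ is the kernel of a non-zero form
\[
\omega=\sum_ia_i\,d\log z_i,\qquad a_i\in\bF_p.
\]
At a given point, consider the indices $i$ with $a_i\neq0$ such that $\{z_i=0\}$ passes through the point and is not contained in $E$. If there were two of them, $i$ and $j$, then $\sF$ would be singular along $\{z_i=z_j=0\}$, which meets $U$. So there is at most one. Then $\omega$ or $z_i\omega$ is a section of $\Omega_{X'}(\log E)$ that does not vanish at the point. Thus $\sF$ is log regular on the toroidal variety $X'$, and we conclude by (T2).
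\end{proof}

\begin{lemma}\label{lem:normalform}
Let $X$ be regular with snc boundary $E$. Let $u$ be a regular function such that $du$ has no zero outside $E$ and $\ker(du)$ is log regular. Then \'etale-locally at every point we have $u=h^p+\mathbf x^{\mathbf a}$ with $\mathbf a\not\equiv0\bmod p$, in coordinates for which $E$ is a union of coordinate hyperplanes.
\end{lemma}
\begin{proof}
This is essentially in \cite{Gir83}; we include the short argument. Choose parameters at $x$ with $E=\{x_1\cdots x_r=0\}$. We have $du=\mu\eta$, where $\mu$ is a product of powers of $x_1,\dots,x_r$ and $\eta$ is a logarithmic form that does not vanish at $x$.

The operators $\vartheta_i=x_i\partial_i$ preserve the ideal $(\mu)$ and send $u$ into it. The operator $\prod_i(1-\vartheta_i^{p-1})$ is a projection of $\sO_{X,x}$ onto its subring of $p$-th powers. Hence $u=h^p+\mu g$ with $h,g\in\sO_{X,x}$, and $\eta=dg+g\,d\log\mu$. If $\mu$ is a $p$-th power, we change $h$ so that $g(x)=0$.

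If $g(x)\neq0$, then some exponent of $\mu$ is prime to $p$, and \'etale-locally we absorb $g$ into the corresponding coordinate. If $g(x)=0$, then $dg$ does not vanish at $x$ as a logarithmic form. So $x_1,\dots,x_r,g$ is part of a system of parameters.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}, and of Theorem~\ref{thm:A} in corank one]
Enlarge $Z$ (or choose it, in the case of Theorem~\ref{thm:C}) so that on its complement $X$ and $u$ are regular and $du$ has no zero. Theorem~\ref{thm:corank1} and Lemma~\ref{lem:domination} give $f$ and $E$ satisfying Theorem~\ref{thm:A}(a). If $u$ is regular on $X$, Lemma~\ref{lem:normalform} proves Theorem~\ref{thm:C}.

In general we multiply $u$ locally on $X'$ by the $p$-th power of a monomial, to make it regular. By Lemma~\ref{lem:normalform} we have $f^*\sF=\ker d(\mathbf x^{\mathbf a})$ with some $a_j$ prime to $p$. This foliation is the saturation of the span of the derivations $a_jx_i\partial_i-a_ix_j\partial_j$, which proves Theorem~\ref{thm:A}(b).
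\end{proof}

\subsection{Stacky resolution}\label{ss:stack2}
We use two results on quotients of Deligne--Mumford stacks by $1$-foliations \cite[\S3.3]{Pos24}. The quotient of a tame stack is tame. On a regular stack, a $1$-foliation is regular if and only if the quotient is regular.

\begin{proof}[Proof of Theorem~\ref{thm:B} in corank one]
Let $X_1$ be the normalization of $X$ in $K_1$, so that $X=X_1/\sG$. By the rank one case there is a proper birational $\sX_1\to X_1$, from a regular tame Deligne--Mumford stack on which $\sG$ is regular. Then $\sX'=\sX_1/\sG$ is a regular tame Deligne--Mumford stack, with a proper birational morphism $f\colon\sX'\to X$. The quotient of $\sX'$ by $f^*\sF$ is the Frobenius twist of $\sX_1$, which is regular. Therefore $f^*\sF$ is regular.
\end{proof}

\end{document}
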